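\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{example}[theo]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Density and weak approximation]{On density and weak approximation in the Tsen--Lang theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over the function field $K$ of an $n$-dimensional complex variety, a hypersurface of degree $d$ in more than $d^n$ variables has a rational point. For $n\ge 2$, the known conditions for Zariski density of the rational points grow faster than any polynomial in $d$. We prove density for every smooth hypersurface in at least $7^nd^n$ variables; the exponent of $d$ is optimal. We also prove that, with $7^nd^{n+2}$ variables, weak approximation holds at all divisorial places of $K$, including those of bad reduction. The density theorem holds for arbitrary systems of forms of large Birch rank, with a bound which is linear in the number of forms.
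\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field and let $K$ be a finitely generated extension of $k$ of transcendence degree $n\ge1$. Consider a system $f=(f_1,\dots,f_r)$ of forms in $K[x_1,\dots,x_N]$, of positive degrees $d_1,\dots,d_r$, and set
\begin{equation}\label{rho}
\rho=d_1^n+\dots+d_r^n .
\end{equation}
The Tsen--Lang theorem \cite{La} asserts that the variety $X\subseteq\PP^{N-1}_K$ defined by $f$ has a rational point as soon as $N>\rho$. It says little about where the rational points lie: applied to linear sections, it only shows that the closure of $X(K)$ has codimension at most $\rho$ in $\PP^{N-1}_K$. One would like to know whether, for smooth $X$, a condition of the same kind makes $X(K)$ Zariski dense, or even dense in $\prod_{v\in S}X(K_v)$ for every finite set $S$ of places. The latter property is called \emph{weak approximation}.

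For $n=1$ both questions belong to the theory of rationally connected varieties. In characteristic zero, density follows from \cite{KMM}. Weak approximation was proved at places of good reduction in \cite{HT}, and at all places for hypersurfaces of low degree through the work of de Jong and Starr (see \cite{Ha} and references therein). Over complex curves it is now known for all rationally connected varieties (see \cite{Wu}, which builds on \cite{DGX}, and references therein).

Much less is known for $n\ge2$, where weak approximation may fail already for tori (see \cite{CGP}). Zariski density can be deduced from the unirationality constructions of \cite{HMP,BR}, or from the refinement of Brauer's theorem \cite{Br} due to Bik, Draisma and Snowden \cite{BDS}, which was made effective by Lampert \cite{Lam}. All these arguments proceed by induction on the degree, and their bounds grow much faster than any polynomial in it. To our knowledge, no polynomial bound was known for either question, even over $\mathbb{C}(t_1,t_2)$. In this paper we give such bounds for all $n$.

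Let us describe the method. We look for zeros $x$ of $f$ whose coordinates have degree at most $E$ in a transcendence basis $t_1,\dots,t_n$ of $K$, with $E$ large. The obstructions to deforming $x$ lie in the cokernel of a linear map between spaces whose dimensions have order $E^n$. Over a curve one removes the obstructions by attaching rational curves. Here we do not try to remove them. We degenerate the equations to a system with constant coefficients, indexed by the unit cubes of a lattice, and we find in this way a zero for which the cokernel has dimension $O(E^{n-1})$. So small a cokernel is annihilated by a single polynomial $g$ of degree $o(E)$, and this allows us to solve all the perturbed equations whose perturbation is a suitable multiple of $g^2$.

The hypotheses will be expressed through the \emph{Birch rank} $\rk f$. This is the least codimension in $\overline K^N$ of the set $\{\nabla h=0\}$, where $h$ runs over the nontrivial $\overline K$-linear combinations of forms $f_l$ of one and the same degree. The empty set has infinite codimension. A \emph{divisorial place} of $K$ is the order of vanishing along a prime divisor of some normal $k$-variety with function field $K$. Throughout the paper, the characteristic of $k$ is zero or larger than all the degrees $d_l$. Our main theorem, proved in Section~\ref{final}, is the following.

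\begin{theo}\label{main}
Let $X\subset\PP^{N-1}_K$ be defined by a system $f$ of forms of degrees $d_1,\dots,d_r\ge2$, and let $X^{\rm sm}$ be its smooth locus.
\begin{enumerate}
\item[$(a)$] If
\[
\rk f\ge 7^n(d_1^n+\dots+d_r^n),
\]
then $X(K)$ is Zariski dense in $X$.
\item[$(b)$] If $f$ is a single form of degree $d$ and
\[
\rk f\ge 7^nd^{n+2},
\]
then $X^{\rm sm}(K)$ is dense in $\prod_{v\in S}X^{\rm sm}(K_v)$ for every finite set $S$ of divisorial places of $K$.
\end{enumerate}
\end{theo}

For a smooth hypersurface we have $\rk f=N$. No assumption is made on the degrees of the coefficients or on the reduction of $X$ at the places in $S$. In Subsection~\ref{conseq} we deduce an extension theorem for rational maps into hypersurfaces. There we also recall a smooth hypersurface in $d^n$ variables without rational points, which shows that the exponent in $(a)$ cannot be lowered. We do not reach the exact range $N>d^n$, because of the factor $7^n$, and we do not claim that the exponent $n+2$ in $(b)$ is optimal.

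Two recent works also deal with bases of higher dimension. Mishra \cite{Mi}, following Browning and Yamagishi, studies spaces of morphisms from higher dimensional sources to a fixed hypersurface, which corresponds to constant coefficients. Wu \cite{Wu} derives from the case of curves an approximation result along one divisor of certain real surfaces.

\section{Preliminary results}

We regard gradients as row vectors. The next estimate uses the restriction to a diagonal which is familiar from Birch's paper \cite{Bi}.

\begin{proposition}\label{indep}
Let $f$ be a system of forms over an algebraically closed extension $L$ of $k$, with $\rk f\ge B\ge1$. For $y=(y_1,\dots,y_M)\in(L^N)^M$ write
\[
\nabla f_l(u_1y_1+\dots+u_My_M)=\sum_{|\alpha|=d_l-1}u^\alpha P_{l,\alpha}(y).
\]
Let $G_1,\dots,G_\nu$ be the sums of the $P_{l,\alpha}$ over $\nu$ pairwise disjoint nonempty sets of pairs $(l,\alpha)$. Then the set of all $y$ for which $G_1(y),\dots,G_\nu(y)$ are linearly dependent has codimension at least $B-\nu+1$.
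\end{proposition}

\begin{proof}
The nontrivial combinations of the $G_i$ are parametrized, up to scalars, by $\PP^{\nu-1}$. Hence it is enough to show that the zero set $Z$ of $\sum\lambda_{l,\alpha}P_{l,\alpha}$ has codimension at least $B$ whenever $\lambda\ne0$. Let $m$ be the largest degree $d_l$ for which some $\lambda_{l,\alpha}$ is nonzero. If $m=1$, the combination is a nonzero constant vector and $Z$ is empty.

If $m\ge2$, let $Z'$ be the zero set of the homogeneous part of degree $m-1$ of the combination. Intersecting the projective closure of $Z$ with the hyperplane at infinity, we get $\dim Z\le\dim Z'$. For $s\in L^M$ and $y=(s_1v,\dots,s_Mv)$, this homogeneous part equals
\[
\sum_{d_l=m}\Big(\sum_\alpha\lambda_{l,\alpha}\binom{m-1}{\alpha}s^\alpha\Big)\nabla f_l(v).
\]
The multinomial coefficients are nonzero in $L$, so we can fix $s$ for which this is the gradient of a nontrivial combination of the $f_l$. The cone $Z'$ then meets the linear space $\{(s_1v,\dots,s_Mv):v\in L^N\}$ in codimension at least $B$. Since all components of $Z'$ contain the origin, $Z'$ has codimension at least $B$.
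\end{proof}

\begin{corollary}\label{irred}
If $\rk f\ge2r+1$, then the affine cone $\{f=0\}$ is geometrically irreducible.
\end{corollary}

\begin{proof}
By Proposition~\ref{indep} with $M=1$, the $r$ gradients are independent outside a set of codimension at least $r+2$. So the cone is a complete intersection which is regular in codimension one. It is therefore normal, and it is connected.
\end{proof}

\begin{definition}
Let $F$ be a form of degree $d$ and let $p,q$ be two vectors. The \emph{polar system} of $F$ with respect to $(p,q)$ consists of the forms $F_{ij}$ of degree $d-i-j$ defined by
\begin{equation}\label{polar}
F(x+\sigma p+\tau q)=F(\sigma p+\tau q)+\sum_{i+j<d}\sigma^i\tau^jF_{ij}(x).
\end{equation}
In particular $F_{00}=F$.
\end{definition}

\begin{proposition}\label{polarrank}
If $\rk F\ge B\ge d$, then for $(p,q)$ in a dense open subset of $\overline K^{2N}$ the polar system has Birch rank at least $B-d+1$.
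\end{proposition}

\begin{proof}
With the notation of Proposition~\ref{indep}, $\nabla F_{ij}(x)=P_\alpha(x,p,q)$ for $\alpha=(d-1-i-j,i,j)$. At most $d$ of the forms $F_{ij}$ have a given degree. Their gradients are thus dependent on a set of triples $(x,p,q)$ of codimension at least $B-d+1$. For general $(p,q)$, the same bound holds for the corresponding set of vectors $x$. This set contains $\{\nabla h=0\}$ for every nontrivial combination $h$ of these forms.
\end{proof}

\section{Basic properties of the cubical system}\label{cubical}

In this section the system $f$ has coefficients in $k$. Boxes are subsets of $\Z^n$, and for $Q=\prod[p_i,q_i]$ and an integer $m\ge0$ we write $mQ=\prod[mp_i,mq_i]$. A \emph{unit cube} is a box of the form $b-[0,1]^n$. We let $E$ be a large integer; the constants implied by the symbol $O$ never depend on $E$.

For a family $y=(y_b)_{b\in[0,E]^n}$ of vectors of $k^N$ and a unit cube $C\subset[0,E]^n$, put
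\[
y_C=\sum_{b\in C}z^by_b\in k[z_1,\dots,z_n]^N .
\]

\begin{definition}
The \emph{cubical system} of $f$ consists of the identities $f(y_C)=0$, for all unit cubes $C\subset[0,E]^n$. Its variety of solutions is denoted by $Y(f)$.
\end{definition}

For $a\in(d_l-1)C$, let $G_{l,a}(y)$ be the coefficient of $z^a$ in $\nabla f_l(y_C)$. It does not depend on the choice of $C$. Indeed, for $d_l=1$ it is constant, and for $d_l>1$ it involves only the vertices of the smallest face of $C$ whose convex hull contains $a/(d_l-1)$.

\begin{definition}
For $b\in[2,E]^n$ let $Q_b=b-[0,2]^n$. We call $b$ \emph{good} for $y$ if the vectors
\[
G_{l,a}(y),\qquad 1\le l\le r,\quad a\in(d_l-1)Q_b,
\]
are linearly independent, and \emph{bad} otherwise.
\end{definition}

The number of these vectors is
\[
\nu=\sum_l(2d_l-1)^n\le2^n\rho .
\]
They depend only on the $y_{b'}$ with $b'\in Q_b$, and they have the form required in Proposition~\ref{indep}. So, if $\rk f\ge B$, the condition that $b$ be bad has codimension at least $B-\nu+1$ in these variables.

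\begin{proposition}\label{count}
Assume that $\rk f\ge7^n\rho$. For every $s\ge0$, the set of all $y\in Y(f)$ with at least $s$ bad points has dimension at most
\[
(N-\rho)E^n+O(E^{n-1})-5^{-n}s,
\]
where the implied constant does not depend on $s$.
\end{proposition}

\begin{proof}
Given such a $y$, choose a maximal set $I$ of bad points whose boxes $Q_b$ are pairwise disjoint. Every bad point is at distance at most $2$ from $I$ in the maximum norm, whence $|I|\ge5^{-n}s$. Let $Z$ consist of the points of $[0,E]^n$ which are at distance at most $2$ from $I$ or lie outside $[2,E]^n$. Then $Z$ contains the boxes $Q_b$ with $b\in I$, and
\[
|Z|\le5^n|I|+O(E^{n-1}).
\]
There are finitely many possibilities for $I$. We fix one and bound the dimension of the set $Y_I$ of those $y\in Y(f)$ for which all points of $I$ are bad and all points outside $Z$ are good.

As the boxes are disjoint, the vectors $(y_b)_{b\in Z}$ range over a set of dimension at most $N|Z|-(7^n\rho-\nu+1)|I|$. We now add the vectors $y_b$ with $b\notin Z$ one at a time, in lexicographic order. When we reach $b$, the vectors at the other vertices of $C=b-[0,1]^n$ have already been chosen. The derivative of $f_l(y_C)$ with respect to $y_b$ is $z^b\nabla f_l(y_C)$. Hence the Jacobian matrix of the equations $f(y_C)=0$ in the unknown $y_b$ contains the $\rho$ rows $G_{l,a}(y)$ with $a\in(d_l-1)C$. These rows are independent on $Y_I$, because $b$ is good. So each step adds at most $N-\rho$ to the dimension, and
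\[
\dim Y_I\le(N-\rho)(E+1)^n+\rho|Z|-(7^n\rho-\nu+1)|I| .
\]
The statement follows, since $7^n\rho\ge5^n\rho+2^n\rho\ge5^n\rho+\nu$.
\end{proof}

\section{Zeros with few obstructions}\label{few}

In this section and in the next one, $f$ is a system over $K$ with $\rk f\ge7^n\rho$. Linear forms are allowed.

Fix a separating transcendence basis $t_1,\dots,t_n$ of $K$ over $k$. Put $R=k[t]$ and $e=[K:k(t)]$. Choose a primitive element $\theta$ of $K$ over $k(t)$ which is integral over $R$, and let
\[
A=R[\theta],\qquad U=k\oplus k\theta\oplus\dots\oplus k\theta^{e-1},
\]
so that $A=R\otimes_kU$ as an $R$-module. Let $R_j\subset R$ be the space of polynomials of degree at most $j$ in each variable, and let $A_j=R_j\otimes U$. After clearing denominators, we assume that $f$ has coefficients in $A$.

By semicontinuity of fibre dimension, the specializations of $f$ have Birch rank at least $7^n\rho$ on a dense open subset of $\operatorname{Spec}A$. We can therefore choose $t^0\in k^n$ such that, with $z=t-t^0$, we have $A/(z)\cong k^e$ and the $e$ corresponding specializations $f^{(1)},\dots,f^{(e)}$ all have Birch rank at least $7^n\rho$. We identify $U$ with $A/(z)=k^e$. Notice that $A_j=\bigoplus_{b\in[0,j]^n}z^bU$.

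Let $\Gamma_l$ be the symmetric multilinear form with $\Gamma_l(x,\dots,x)=f_l(x)$. For a suitable constant $c$, its restriction to vectors of $U^N$ can be written as
\[
\Gamma_l=\sum_{\kappa\in[0,c]^n}z^\kappa\,\Gamma_{l,\kappa},
\]
where the $\Gamma_{l,\kappa}$ are $k$-multilinear with values in $U$. The map $\Gamma_{l,0}$ acts on each of the $e$ factors of $U^N=(k^N)^e$ as the multilinear form of the corresponding specialization of $f_l$.

Let $E=2H$ be even. For $x\in A_E^N$ and $j\ge0$, the differential $D_x\colon K^N\to K^r$ of $f$ at $x$ restricts to a $k$-linear map
\[
D_x\colon A_j^N\longrightarrow T_j:=\bigoplus_{l=1}^rA_{(d_l-1)E+j+c}.
\]

\subsection{Properties of the weights}
We shall use a degeneration given by convex weights on lattice points, as in the theory of Gr\"obner degenerations and regular subdivisions (see, e.g., \cite{St}). For $b,a\in\Z^n$ and $m\ge1$ set
\[
\varphi(b)=\sum_{i=1}^n(2E-b_i)^2,\qquad
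\varphi_m(a)=\min_{b^1+\dots+b^m=a}\ \sum_{j=1}^m\varphi(b^j).
\]
The function $\varphi_m$ is a sum of functions of the single coordinates. The minimum is attained exactly when, in each coordinate, the $b^j$ differ by at most $1$. This gives the following facts, where $e_i$ denotes the $i$-th unit vector.
\begin{enumerate}
\item[(W1)] If $C$ is a unit cube and $a\in mC$, then the minimizing tuples are the $m$-tuples of vertices of $C$ with sum $a$.
\item[(W2)] If $m(h-1)<a_i\le mh$ for an integer $h$, then
\[
\varphi_m(a)-\varphi_m(a-e_i)=2h-1-4E.
\]
In particular $\varphi_m$ is convex in each coordinate, and strictly decreasing as long as the coordinate is at most $2mE$.
\end{enumerate}
We also set $\psi(b)=\sum_i\big(2b_i(b_i-1)-4Eb_i\big)$. Then $\psi(b+e_i)-\psi(b)=4b_i-4E$, so $\psi$ is strictly decreasing in each coordinate on $[1,H]^n$. Moreover:
\begin{enumerate}
\item[(W3)] If $b\in[1,H]^n$ and $a\in mQ_{2b}$, then $\beta\mapsto\psi(\beta)+\varphi_m(a+b-\beta)$ attains its minimum on $\Z^n$ only at $\beta=b$.
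\end{enumerate}
Indeed, this is a sum of convex functions of the single coordinates. Since $m(2b_i-2)\le a_i\le2mb_i$, by (W2) its increment from $b$ to $b+e_i$ is at least
\[
(4b_i-4E)-(4b_i-1-4E)=1,
\]
and its increment from $b$ to $b-e_i$ is at least
\[
(4b_i-3-4E)-(4b_i-4-4E)=1 .
\]

\subsection{The degeneration}

\begin{proposition}\label{small}
For every large even $E$ there is $x\in A_E^N$ such that $f(x)=0$ and
\[
\dim_k T_H/D_x(A_H^N)=O(E^{n-1}).
\]
\end{proposition}

\begin{proof}
Since $f(A_E^N)\subset T_E$, the cone $\cS=\{x\in A_E^N:f(x)=0\}$ satisfies
\begin{equation}\label{lower}
\dim\cS\ge\dim A_E^N-\dim T_E=e(N-\rho)E^n+O(E^{n-1}).
\end{equation}
For a family $y=(y_b)_{b\in[0,E]^n}$ of vectors of $U^N$ and $\eps\in k^*$, put
\[
x(y,\eps)=\sum_b\eps^{\varphi(b)}z^by_b .
\]
Let $\cT$ be the closure of $\{(y,\eps):\eps\ne0,\ x(y,\eps)\in\cS\}$ in the space of all pairs $(y,\eps)$ with $\eps\in k$, and let $\cS_0$ be its fibre over $\eps=0$. As $\cS$ is a cone, every component of $\cT$ contains $(0,0)$. Hence $\dim\cS_0=\dim\cS$.

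Let $C\subset[0,E]^n$ be a unit cube, $m=d_l$ and $a\in mC$. The coefficient of $z^a$ in $f_l(x(y,\eps))$ is
\[
\sum_{\kappa+b^1+\dots+b^m=a}\eps^{\varphi(b^1)+\dots+\varphi(b^m)}\,\Gamma_{l,\kappa}(y_{b^1},\dots,y_{b^m}).
\]
By (W1) and (W2), all exponents of $\eps$ are at least $\varphi_m(a)$, with equality exactly when $\kappa=0$ and all $b^j$ lie in $C$. Dividing by $\eps^{\varphi_m(a)}$ and setting $\eps=0$, we obtain
\[
\cS_0\subset Y(f^{(1)})\times\dots\times Y(f^{(e)}).
\]
A comparison of \eqref{lower} with Proposition~\ref{count} shows that there is $y^0\in\cS_0$ whose $e$ components have only $O(E^{n-1})$ bad points each.

Next we degenerate the differential. We apply $D_{x(y,\eps)}$ to
\[
\xi=\sum_{\beta\in[1,H]^n}\eps^{\psi(\beta)}z^\beta\xi_\beta,\qquad \xi_\beta\in U^N .
\]
For each $l$, each $b\in[1,H]^n$ and each $a\in(d_l-1)Q_{2b}$, consider the coefficient of $z^{a+b}$ in the $l$-th component of the result. These coefficients are all different ones, because for fixed $b$ the exponent $a+b$ runs over the box
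\[
\prod_i\big[(2d_l-1)(b_i-1)+1,\ (2d_l-1)b_i\big],
\]
and these boxes are disjoint. With $m=d_l-1$, the coefficient is
\[
d_l\sum_{\kappa+\beta+b^1+\dots+b^m=a+b}\eps^{\psi(\beta)+\varphi(b^1)+\dots+\varphi(b^m)}\,\Gamma_{l,\kappa}(y_{b^1},\dots,y_{b^m},\xi_\beta).
\]
If $m\ge1$, the coordinates of $a+b-\beta$ are at most $mE+H\le2mE$. By (W2) and (W3), the exponent of $\eps$ is then at least $\psi(b)+\varphi_m(a)$, with equality exactly when $\kappa=0$, $\beta=b$ and the tuple $(b^j)$ is minimizing. If $m=0$, then $a=0$ and $\beta=b-\kappa$; the same conclusion holds with $\varphi_0(0)=0$, because $\psi$ is decreasing.

Divide each of these coefficients by $\eps^{\psi(b)+\varphi_m(a)}$. We get a linear map of the variables $\xi_\beta$ whose matrix is polynomial in $(y,\eps)$. At $(y^0,0)$ this matrix is block diagonal, with one block for each $b\in[1,H]^n$ and each of the $e$ specializations. By (W1), the rows of the block are the vectors $G_{l,a}$ with $a\in(d_l-1)Q_{2b}$, evaluated at the corresponding component of $y^0$. So the block has rank $\nu$ whenever $2b$ is good, and the total rank is at least $e\nu H^n-O(E^{n-1})$.

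The rank is lower semicontinuous and the points with $\eps\ne0$ are dense in $\cT$. Hence for some $x\in\cS$ the same lower bound holds for the rank of $D_x$ on $A_H^N$. Finally,
\[
\dim T_H=e\sum_l\big((2d_l-1)H+c+1\big)^n=e\nu H^n+O(E^{n-1}).\qedhere
\]
\end{proof}

\section{Local deformation of a zero}\label{local}

For each large even $E$ we fix a zero $x$ as in Proposition~\ref{small}. The first step uses a standard property of linear spaces of matrices of bounded rank, due to Flanders \cite{Fl}, whose short proof we include.

\begin{proposition}\label{ann}
There are an integer $\gamma=O(E^{1-1/n})$ and a nonzero $g\in R_\gamma$ such that
\begin{equation}\label{annih}
gT_j\subset D_x(A_{j+\gamma}^N)\qquad\text{for all }j\ge H .
\end{equation}
\end{proposition}

\begin{proof}
Put $M_j=T_j/D_x(A_j^N)$. As $D_x$ is $R$-linear, multiplication induces maps $R_a\times M_j\to M_{j+a}$. For $a\le H$, the space $T_{H+a}$ is the sum of the spaces $z^\delta T_H$ with $\delta\in\{0,a\}^n$, so that $\dim M_{H+a}\le2^n\dim M_H$. By Proposition~\ref{small} we can thus choose $a=O(E^{1-1/n})$ with
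\[
\dim R_a=(a+1)^n>\dim M_{H+a}.
\]
Choose $w\in M_H$ for which the subspace $R_aw$ of $M_{H+a}$ has the largest dimension, and let $h_1w,\dots,h_sw$ be a basis of it. There is a nonzero $g_0\in R_a$ with $g_0w=0$.

We claim that $g_0w'\in R_aw$ for every $w'\in M_H$. Otherwise the vectors
\[
h_1(w+\lambda w'),\ \dots,\ h_s(w+\lambda w'),\ g_0w'
\]
would be independent for $\lambda=0$, and hence for some $\lambda\in k^*$. They all lie in $R_a(w+\lambda w')$, since $g_0(w+\lambda w')=\lambda g_0w'$, and this contradicts the choice of $w$.

It follows that $g_0^2w'=0$ in $M_{H+2a}$ for all $w'\in M_H$. This is \eqref{annih} for $j=H$, with $g=g_0^2$ and $\gamma=2a$. The other cases follow, because $R_{j-H}T_H$ spans $T_j$.
\end{proof}

From now on $E$ is so large that $2\gamma+1\le H$. The next statement is a version with bounded degrees of Tougeron's implicit function theorem \cite{To}.

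\begin{proposition}\label{deform}
Let $J=D_x(A_{E-\gamma}^N)$. The formula $\Theta(\xi)=g^{-1}f(x+g\xi)$ defines a polynomial map of $k$-vector spaces
\[
\Theta\colon A_{E-\gamma}^N\longrightarrow J,
\]
which vanishes at $0$ and is smooth there, with differential $D_x$. Moreover, for every $w\in T_{E-2\gamma}$ there are $\eps\in k^*$ and $x'\in A_E^N$ such that
\[
f(x')=\eps g^2w .
\]
\end{proposition}

\begin{proof}
We have $\Theta(\xi)=D_x\xi+gQ(\xi)$, where the $l$-th component of $Q(\xi)$ is
\[
\sum_{i=2}^{d_l}\binom{d_l}{i}g^{i-2}\,\Gamma_l(\underbrace{x,\dots,x}_{d_l-i},\underbrace{\xi,\dots,\xi}_{i})\in A_{d_lE-2\gamma+c}.
\]
Thus $Q(\xi)\in T_{E-2\gamma}$, and $gT_{E-2\gamma}\subset J$ by \eqref{annih}. So $\Theta$ takes values in $J$, and its differential at $0$ is onto by the definition of $J$. The image of $\Theta$ then contains a Zariski neighbourhood of $0$ in $J$, and therefore a point $\eps gw$ with $\eps\ne0$.
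\end{proof}

\section{Rational points and proof of Theorem \ref{main}}\label{final}

\subsection{Proof of Theorem \ref{main} $(a)$}
We keep the notation of Sections~\ref{few} and~\ref{local}. By \eqref{annih} the map $D_x\colon K^N\to K^r$ is onto. So $x$ is a smooth point of the affine cone $\widehat X$ over $X$, with tangent space $\ker D_x$. Let
\[
\Sigma=\ker D_x\cap A_{E-\gamma}^N,
\]
and let $V\subset\ker D_x$ be the $K$-span of $\Sigma$. We first show that $V=\ker D_x$.

By \eqref{annih} there is a $k$-linear map $\eta\colon T_H\to A_{H+\gamma}^N$ with $D_x\eta(w)=gw$. If $w$ and $z_iw$ both lie in $T_H$, then $z_i\eta(w)-\eta(z_iw)\in\Sigma$, because $H+\gamma+1\le E-\gamma$. Let $u$ run over the $er$ standard basis vectors of $U^r$. By induction on $a$,
\[
\eta(z^au)\equiv z^a\eta(u)\pmod V\qquad\text{whenever }z^au\in T_H .
\]
Moreover $g\xi-\eta(D_x\xi)\in\Sigma$ for all $\xi\in U^N$, and $U^N$ spans $K^N$ over $k(t)$. Hence the $er$ vectors $\eta(u)$ span $K^N/V$ over $k(t)$. This gives $\dim_KK^N/V\le r$, so that $V=\ker D_x$.

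By Proposition~\ref{deform}, the fibre $\Theta^{-1}(0)$ is smooth at $0$, with tangent space $\Sigma$. Let $W$ be its irreducible component through $0$. The map $\xi\mapsto x+g\xi$ extends to a $K$-affine map $A_{E-\gamma}^N\otimes_kK\to K^N$, which sends $W(k)$ into $\widehat X(K)$. Since $W(k)$ is Zariski dense in $W_K$, it restricts to a morphism $W_K\to\widehat X$. Its differential at $0$ has image $V=T_x\widehat X$, and both varieties are smooth at the points in question. By Corollary~\ref{irred} the morphism is dominant. The image of $W(k)$ is therefore a Zariski dense set of rational points of $\widehat X$.\qed

\subsection{Proof of Theorem \ref{main} $(b)$}
Write $F$ for the given form. We construct approximate zeros $y$ of $F$ in a fixed plane of $K^N$, and we cancel $F(y)$ by adding a vector for which all the mixed terms in \eqref{polar} vanish. Removing mixed terms in this way goes back to Brauer \cite{Br}.

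\subsubsection{Choice of coordinates}
We may assume that $S$ is nonempty. By the approximation theorem for valuations, choose $t_1\in K$ which is a uniformizer at every $v\in S$, and $t_2,\dots,t_n\in K$ whose residues form a separating transcendence basis of the residue field of every $v\in S$. Then $dt_1,\dots,dt_n$ generate the module of differentials of the valuation ring of $v$ over $k$. So $t$ is a separating transcendence basis of $K$, and every $v\in S$ extends the $t_1$-adic valuation of $k(t)$. By part $(a)$, $X^{\rm sm}(K)$ is nonempty. We may therefore enlarge $S$ to the set of all such extensions.

Define $R$ and $A$ as in Section~\ref{few}, and scale $F$ so that its coefficients lie in $A$. Let $\cO=A\otimes_RR_{(t_1)}$. Its $t_1$-adic completion $\widehat\cO$ is an open subring of $\widehat K=\prod_{v\in S}K_v$. The ideals $t_1^\ell\widehat\cO$ form a basis of neighbourhoods of $0$, and we have $K\cap\widehat\cO=\cO$ and $A\cap t_1^\ell\cO=t_1^\ell A$.

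A given point of $\prod_{v\in S}X^{\rm sm}(K_v)$ is represented by a vector $\hat p\in\widehat\cO^N$ with $F(\hat p)=0$. By smoothness there is $\hat q\in\widehat\cO^N$ such that $\nabla F(\hat p)\,\hat q$ is invertible in $\widehat K$. Fix $\ell\ge1$. It suffices to find a zero of $F$ in $K^N$ congruent to $\hat p$ modulo $t_1^\ell\widehat\cO^N$.

\subsubsection{Approximate zeros of controlled degree}
For $p,q\in\cO^N$ write
\[
F(p+\tau q)=a_0+a_1\tau+\dots+a_d\tau^d .
\]
As $(p,q)$ tends to $(\hat p,\hat q)$, the coefficient $a_0$ tends to $0$, while $a_1$ tends to an invertible element of $\widehat K$. We fix $(p,q)$ so close to $(\hat p,\hat q)$ that
\[
p-\hat p\in t_1^\ell\widehat\cO^N,\qquad \frac{a_0}{a_1}\in t_1^\ell\cO,\qquad
h_i:=(-1)^i\frac{a_ia_0^{i-1}}{a_1^i}\in t_1\cO\quad(2\le i\le d).
\]
The $K$-points of a nonempty open subset of $\widehat K^{2N}$ are Zariski dense, so we may also assume that $(p,q)$ lies in the open set of Proposition~\ref{polarrank}. For $\tau=-(a_0/a_1)\zeta$ we have
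\[
F(p+\tau q)=a_0\big(1-\zeta+h_2\zeta^2+\dots+h_d\zeta^d\big).
\]
The equation $\zeta=1+Z_2\zeta^2+\dots+Z_d\zeta^d$ has a solution in $\Z[[Z_2,\dots,Z_d]]$. For $\mu\ge1$, let $\zeta_\mu\in\cO$ be the value at $Z_i=h_i$ of its part of total degree less than $\mu$, and let $\tau_\mu=-(a_0/a_1)\zeta_\mu$. Then
\[
\tau_\mu\in t_1^\ell\cO,\qquad F(p+\tau_\mu q)\in t_1^\mu\cO .
\]
Let $u\in R$ be prime to $t_1$ and such that $u$ multiplies $a_0/a_1$, the $h_i$ and the coordinates of $p$ and $q$ into $A$. Put
\[
y_\mu=u^{\mu+1}(p+\tau_\mu q).
\]
The coordinates of $y_\mu$ are integer polynomials of degree at most $\mu+1$ in a fixed finite set of elements of $A$. Hence there is a constant $c_1$, independent of $\mu$, such that
\begin{equation}\label{approx}
F(y_\mu)=t_1^\mu w_\mu\qquad\text{with }w_\mu\in A_{c_1\mu}.
\end{equation}

\subsubsection{Cancellation of the error}
Let $f=(F_{ij})$ be the polar system of $F$ with respect to $(p,q)$, where the forms other than $F_{00}=F$ are scaled so as to have coefficients in $A$. For this system
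\[
\rho=\sum_{m=1}^d(d-m+1)m^n\le\frac{d(d+1)}2\,d^n\le\frac34\,d^{n+2}.
\]
By Proposition~\ref{polarrank}, $\rk f\ge7^nd^{n+2}-d+1\ge7^n\rho$. So Sections~\ref{few} and~\ref{local} apply to $f$. For large even $E$ let $g$ and $\gamma$ be as in Proposition~\ref{ann}. Write $g=t_1^jg_1$, with $g_1\in R_\gamma$ prime to $t_1$ and $j\le\gamma$. Take
\[
\mu=d\ell+2\gamma,\qquad y=t_1^{-\ell}g_1y_\mu .
\]
By \eqref{approx},
\[
F(y)=g^2w,\qquad\text{where }w=g_1^{d-2}\,t_1^{2\gamma-2j}\,w_\mu\in A_{d\gamma+c_1\mu}.
\]
Since $\ell$ and $c_1$ are fixed and $\gamma=o(E)$, we have $w\in A_{dE-2\gamma}$ for large $E$. We apply Proposition~\ref{deform} to the element of $T_{E-2\gamma}$ which has $-w$ in the position of $F_{00}$ and $0$ elsewhere. It gives $\eps\in k^*$ and $x'\in A^N$ with
\[
F(x')=-\eps F(y),\qquad F_{ij}(x')=0\quad\text{for }(i,j)\ne(0,0).
\]
Choose $\lambda\in k^*$ with $\lambda^d=\eps$. As $y$ lies in the span of $p$ and $q$, formula \eqref{polar} yields
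\[
F(x'+\lambda y)=F(x')+\lambda^dF(y)=0 .
\]
Dividing by $\lambda t_1^{-\ell}g_1u^{\mu+1}$, we find that
\[
p+\tau_\mu q+\frac{t_1^\ell}{\lambda g_1u^{\mu+1}}\,x'
\]
is a zero of $F$ in $K^N$. Both $g_1$ and $u$ are units of $\cO$, so this zero is congruent to $\hat p$ modulo $t_1^\ell\widehat\cO^N$.\qed

\subsection{A consequence and an example}\label{conseq}
Part $(b)$ has geometric content even when the coefficients are constant.

\begin{corollary}
Let $X\subset\PP^{N-1}_k$ be a smooth hypersurface of degree $d\ge2$, with $N\ge7^nd^{n+2}$. If $D$ is a reduced divisor on a normal variety $V$ of dimension $n$, then every rational map $D\dashrightarrow X$ is the restriction of a rational map $V\dashrightarrow X$. In particular, every irreducible subvariety of $X$ of dimension $n-1$ lies in a unirational subvariety of $X$ of dimension at most $n$.
\end{corollary}

\begin{proof}
Let $K=k(V)$ and let $S$ be the set of places defined by the components of $D$. The given map is a family of points of $X$ over the residue fields. These lift to the completed valuation rings by Hensel's lemma, and Theorem~\ref{main}~$(b)$ gives a point of $X(K)$ with the same reductions. For the last assertion, take $V=\PP^n_k$ and recall that every variety of dimension $n-1$ is birational to a hypersurface in $\PP^n_k$.
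\end{proof}

\begin{example}
We close with the classical example showing that the exponent in Theorem~\ref{main}~$(a)$ is optimal for every $K$. Let $t_1,\dots,t_n$ be local parameters at a smooth closed point of a model of $K$, and consider
\[
F=\sum_{a\in[0,d-1]^n}t^ax_a^d .
\]
This form defines a smooth hypersurface $X$, and $\rk F=d^n$. The embedding $K\subset k((t_1))\cdots((t_n))$ gives a valuation with values in $\Z^n$. At any vector with coordinates in $K$, the nonzero terms of $F$ have valuations which are distinct modulo $d\,\Z^n$. They cannot cancel, and so $X(K)$ is empty.
\end{example}

\end{document}
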